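# Hardness of approximating the covering radius of a lattice in every $\ell_p$ norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that approximating the covering radius of a Euclidean lattice within some constant factor is $\Pi_2$-hard, and that approximating it within a factor $1.09$ is NP-hard. Both results hold, with the same constants, in every $\ell_p$ norm with $1\le p<\infty$. In the $\ell_\infty$ norm we prove $\Pi_2$-hardness for every factor below $2$, which is optimal unless the polynomial hierarchy collapses.

## 1. Introduction

The $\ell_p$ covering radius of a lattice $L$ is
$$\mu_p(L)=\max_{x\in\operatorname{span}L}\ \min_{v\in L}\|x-v\|_p .$$
In the problem $\gamma$-GapCRP$_p$ we are given a rational basis of $L$ and a rational $r>0$, and must distinguish $\mu_p(L)\le r$ (YES) from $\mu_p(L)>\gamma r$ (NO). As in [BL], the lattice need not have full rank. Finite values of $p$ are fixed rationals. All reductions are deterministic, polynomial-time and many-one.

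### Previous results

- Guruswami, Micciancio and Regev [GMR] showed that the exact Euclidean problem is in $\Pi_2$. They also showed that $2$-GapCRP$_p$ is in AM for every $p$, so it is not $\Pi_2$-hard unless the polynomial hierarchy collapses.
- Haviv and Regev [HR] proved $\Pi_2$-hardness for $p=\infty$ and every $\gamma<3/2$. They also obtained some $\gamma>1$ for all sufficiently large $p$.
- Bennett and Ly [BL] proved NP-hardness for $p>35.31\ldots$ with an explicit factor. Their factor is below $1.08$ for $p\le100$ and tends to $9/8$.
- Vallentin [Va] proved that the exact Euclidean problem is $\Pi_2$-complete. The gap in his reduction tends to $1$ as the dimension grows.

To our knowledge, no constant-factor hardness was known for any $p\le35$, and in particular none for $p=2$. Determining the hard factors is the central open question posed in [BL].

### New results

**Theorem 1.** There is an absolute constant $\gamma_0>1$ such that $\gamma_0$-GapCRP$_p$ is $\Pi_2$-hard for every $1\le p<\infty$. In particular, $\gamma_0$-GapCRP$_2$ is $\Pi_2$-complete.

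**Theorem 2.** For every $1\le p<\infty$, the problem $\gamma$-GapCRP$_p$ is NP-hard for every
$$\gamma<\gamma_*=\sqrt{\frac{16}{21}\Big(1+\frac{2(1+\ln 6)}{\pi^2}\Big)}=1.0922\ldots$$

**Theorem 3.** The problem $\gamma$-GapCRP$_\infty$ is $\Pi_2$-hard for every $\gamma<2$.

Theorem 3 is optimal by [GMR]. We do not claim that the constants in Theorems 1 and 2 are optimal, but for $p=2$ only a bounded factor can be hard. Dadush [Da] showed that the slicing conjecture puts $C$-GapCRP$_2$ in coNP for some constant $C$, and Klartag and Lehec [KL] proved that conjecture. So NP-hardness for all constant factors would imply NP $=$ coNP.

For $p=2$ our lattices have full rank. For $p\neq 2$ they do not, unlike those of [HR].

### Method

We start from the viewpoint of Dutour's classification of six-dimensional Delaunay polytopes [Du]. One fixes the vertices of a Delaunay polytope in lattice coordinates and lets the metric vary. If points $v_i$ lie on a sphere with centre $c$ and radius $R$, and $\sum b_i=1$, then
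$$\sum_{i,j}b_ib_j|v_i-v_j|^2=2\Big(R^2-\Big|\sum_i b_iv_i-c\Big|^2\Big).\tag{1}$$
This hypermetric identity makes emptiness of the sphere a system of linear conditions on the metric. We use the freedom in the metric to encode a computation.

For Theorem 1 we deform products of cross-polytopes and segments. Perturbations of $D_4^k\oplus\mathbb Z^l$, the use of the hole classes of $D_4$ as universal variables, and averaging over antipodal vertices all appear in [Va]. There, in dimension $d$, the perturbation has size $\varepsilon=O(1/d)$ and the error is $O(\varepsilon^2d^2)$. The new ingredients are an error bound $O(\varepsilon^2d)$ valid for constant $\varepsilon$, and an encoding of bounded degree.

For Theorem 2 we deform the cube along a subspace constructed by Briët, Regev and Saket [BRS]. For Theorem 3 we prescribe the holes first and then impose their emptiness by linear inequalities on the unit ball. That proof does not use the PCP theorem.

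We write $|x|$ for the Euclidean norm and $A[x]=x^{\mathsf T}Ax$. Other notation is local to each section. Rounding a threshold $r$ to a rational number costs an arbitrarily small factor, and we do so without comment.

## 2. Proof of Theorem 1 for $p=2$

### 2.1 A deformation lemma

A *block* is one of the lattices $2\mathbb Z$ and $D_4=\{z\in\mathbb Z^4:\sum z_i\text{ even}\}$. The Voronoi cell of a block is the convex hull of a set $U$ of unit vectors [CS, Ch. 21]. Congruence modulo the block splits $U$ into *classes*.

- For $2\mathbb Z$ there is one class, $\{\pm1\}$.
- For $D_4$ there are three. One is $C_0=\{\pm e_1,\dots,\pm e_4\}$. The others, $C_{+1}$ and $C_{-1}$, consist of the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ whose signs have product $+1$ and $-1$ respectively.

Each class is centrally symmetric, and is the vertex set of a Delaunay polytope translated to have centre $0$. Vectors in the coset of a class have odd squared length. So those outside the class have length at least $\sqrt3$.

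Distinct points of $U$ are at distance at least $1$. For a convex combination $x=\sum b_uu$, identity (1) therefore gives
$$2(1-|x|^2)\ \ge\ \sum_{u,u'}b_ub_{u'}|u-u'|\ \ge\ \sum_u b_u|u-x|\ \ge\ \operatorname{dist}(x,U).\tag{2}$$

Let $\Lambda=\Lambda_1\oplus\dots\oplus\Lambda_n$ be an orthogonal sum of blocks. For a symmetric matrix $A=(A_{ij})$, partitioned accordingly, put
$$\operatorname{val}(A)=\max_{S_1,\dots,S_n}\ \min_{s\in S_1\times\dots\times S_n}A[s],$$
where $S_i$ ranges over the classes of $\Lambda_i$.

**Lemma 4.** Suppose $\sum_j\|A_{ij}\|\le1$ for every $i$, where $\|\cdot\|$ is the operator norm. Let $0<\varepsilon\le1/32$ and $T=I+\frac\varepsilon2A$. Then
$$0\le\mu_2(T\Lambda)^2-n-\varepsilon\operatorname{val}(A)\le300\,\varepsilon^2n .$$

*Proof.* The hypothesis and $2|e_i||e_j|\le|e_i|^2+|e_j|^2$ give $|A[e]|\le|e|^2$, so $\|A\|\le1$. If all blocks of $s$ are unit vectors, they also give
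$$|A[s+e]-A[s]|\le\sum_i\big(2|e_i|+|e_i|^2\big).\tag{3}$$
Note that $|Ty|^2=|y|^2+\varepsilon A[y]+\frac{\varepsilon^2}4|Ay|^2$.

*Lower bound.* Take classes $S_i$ attaining $\operatorname{val}(A)$, a point $x\in\prod S_i$, and any $y\in x+\Lambda$. Let $F=\{i:y_i\notin S_i\}$, so that $r_i=|y_i|\ge\sqrt3$ for $i\in F$. Choose $s\in\prod S_i$ agreeing with $y$ outside $F$. By (3),
$$|Ty|^2\ge n+\varepsilon A[s]+\sum_{i\in F}(r_i+1)\big(r_i-1-\varepsilon(r_i+3)\big).$$
Each summand is positive and $A[s]\ge\operatorname{val}(A)$. So $Tx$ is at squared distance at least $n+\varepsilon\operatorname{val}(A)$ from $T\Lambda$.

*Upper bound.* Let $x$ be arbitrary. After a lattice translation, each $x_i$ lies in the Voronoi cell of $\Lambda_i$. Write $x_i=u_i+\delta_i$, where $u_i$ is a nearest vertex of that cell, and let $S_i$ be the class of $u_i$. Choose $s\in\prod S_i$ with $A[s]\le\operatorname{val}(A)$.

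Put $\tau=16\varepsilon$. Call $i$ *near* if $|\delta_i|\le\tau$, and *far* otherwise. Define two points $y^+,y^-\in x+\Lambda$ by
$$y_i^\pm=\pm s_i+\delta_i\quad(i\text{ near}),\qquad y_i^\pm=x_i\quad(i\text{ far}).$$
Apply (3) around $\pm s$ and average over the two signs. The average of $|y^\pm|^2+\varepsilon A[y^\pm]$ is at most $\varepsilon A[s]$ plus one contribution from each block.

- A near block contributes at most $1+\tau^2+\varepsilon(2\tau+\tau^2)\le1+296\varepsilon^2$.
- A far block has $|x_i|^2\le1-8\varepsilon$ by (2), and $|x_i\mp s_i|\le2$. It contributes at most $1-8\varepsilon+8\varepsilon=1$.

The average of $\frac{\varepsilon^2}4|Ay^\pm|^2$ is at most $\frac{\varepsilon^2}4(1+\tau^2)n\le\varepsilon^2n$. So one of the two points satisfies $|Ty^\pm|^2\le n+\varepsilon\operatorname{val}(A)+300\varepsilon^2n$. ∎

### 2.2 The reduction

Haviv, Regev and Ta-Shma [HRT] proved that there are constants $B\in\mathbb N$ and $\eta\in(0,1)$, which we take rational, for which the following is $\Pi_2$-hard. The input is a 3-CNF formula $\varphi(X,Y)$ with $m$ clauses, in which each variable occurs at most $B$ times. One must distinguish two cases:

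- YES: for every $X$, some $Y$ satisfies all clauses.
- NO: for some $X^*$, every $Y$ violates at least $\eta m$ clauses.

Discard unused variables. Call a block $2\mathbb Z$ a *spin*. Give each variable two spins $a,b$, and read its truth value as the product $ab\in\{\pm1\}$. This encoding is invariant under a global sign change, so no reference spin of large degree is needed. Let the quadratic form $Q$ be the sum of the following terms.

*Universal terms.* Give each universal variable a block $D_4$, with coordinate $z\in\mathbb R^4$, and the term
$$\big|z-\tfrac12(3a,a,a,b)\big|^2 .$$
For $a,b\in\{\pm1\}$ and $|z|=1$, this equals $4-\langle z,(3a,a,a,b)\rangle$. Its minimum is $1$ on $C_0$, is $1$ on $C_{ab}$, and is $2$ on $C_{-ab}$.

*Clause terms.* Suppose a clause has $l\le3$ distinct variables, and let $\sigma$ be the vector of their $2l$ spins. At most $8$ patterns $\pi\in\{\pm1\}^{2l}$ falsify the clause, and they form a set closed under negation. For each such $\pi$, add $2l-2$ fresh spins $w_j$ and the term
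$$\big(\langle\pi,\sigma\rangle+w_1+\dots+w_{2l-2}\big)^2 .$$
For $\sigma\in\{\pm1\}^{2l}$, its minimum over $w_j\in\{\pm1\}$ is $4$ if $\sigma=\pm\pi$, and $0$ otherwise.

There are $n\le9m+32m=41m$ blocks. A block occurs in at most $8B$ clause terms, each adding at most $10$ to its row sum $\sum_j\|Q_{ij}\|$. It occurs in at most one universal term, which adds at most $5$. Hence $A=Q/\Delta$, with $\Delta=85B$, satisfies the hypothesis of Lemma 4.

Let $k$ be the number of universal variables.

*YES case.* Given the classes, set $X_j=-1$ if the $j$-th $D_4$ block has class $C_{-1}$, and $X_j=+1$ otherwise. Extend $X$ to a satisfying assignment. Every universal term can then be made $1$ and every clause term $0$. So $\operatorname{val}(Q)\le k$.

*NO case.* Choose the classes $C_{X^*_j}$. Suppose the spins encode an assignment that differs from $X^*$ in $d$ universal variables. This assignment violates at least $\eta m-Bd$ clauses. Therefore
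$$Q\ge k+d+4\max(0,\eta m-Bd)\ge k+\eta m/B .$$

Put $g=\eta/(41B\Delta)$ and $\varepsilon=g/600$, and output the lattice $T\Lambda$. Let $R=n+\varepsilon k/\Delta+\varepsilon gn/2$, so $R\le2n$. By Lemma 4, $\mu_2^2\le R$ in the YES case. In the NO case,
$$\mu_2^2\ge R+\varepsilon gn/2\ge(1+\varepsilon g/4)R .$$
Since $\varepsilon$ and $g$ are absolute constants, Theorem 1 follows for $p=2$. ∎

## 3. Proof of Theorem 2 for $p=2$

### 3.1 A subspace from Smooth Label Cover

An instance of Smooth Label Cover consists of a regular graph $(V,E)$ and maps $\pi_{ev},\pi_{ew}:[n]\to[k]$ for each edge $e=vw$. A labelling $\lambda:V\to[n]$ satisfies $e$ if $\pi_{ev}(\lambda(v))=\pi_{ew}(\lambda(w))$. We use the following theorem of [GRSW], as stated in [BRS, §2].

*For all $\zeta,\nu>0$ there are constants $n,k$, and a constant $t$ depending only on $\zeta$, such that it is NP-hard to distinguish fully satisfiable instances (YES) from instances in which every labelling satisfies less than a $\zeta$ fraction of the edges (NO). In these instances every fibre of every $\pi_{ev}$ has size at most $t$. Moreover, $\Pr_{e\ni v}[\pi_{ev}(i)=\pi_{ev}(i')]\le\nu$ for all $v$ and all $i\ne i'$.*

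Following [BRS], let $H$ be the space of families $a=(a_v)_{v\in V}$, with $a_v\in\mathbb R^n$, such that
$$\sum_{i\in\pi_{ev}^{-1}(j)}a_v(i)=\sum_{i\in\pi_{ew}^{-1}(j)}a_w(i)\qquad(e=vw\in E,\ j\in[k]).$$
The next lemma is the decoding argument of [GRSW, BRS], in the form we need.

**Lemma 5.** For each $\eta\in(0,1/4)$ there are $\zeta,\nu>0$ such that, in the NO case, every $a\in H$ with $\mathbb E_v|a_v|^2\le3$ satisfies $\Pr_v[\|a_v\|_\infty>\eta]\le\eta$.

*Proof.* Put $R=24/\eta$ and $\zeta=\frac\eta2\big(\frac{\eta^2}{4R}\big)^2$. This fixes $t$. Choose $\nu$ with $\nu(16t^2R/\eta^2)^2\le\eta/8$. Let $M_v=\{i:|a_v(i)|\ge\eta/(4t)\}$. If $|a_v|^2\le R$, then $|M_v|\le16t^2R/\eta^2$.

Suppose the conclusion fails, and pick a random oriented edge $e=vw$. Both endpoints are uniformly distributed. By Markov's inequality and the choice of $\nu$, the following hold together with probability at least $\eta-4\cdot\eta/8=\eta/2$:

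- $\|a_v\|_\infty>\eta$;
- $|a_v|^2\le R$ and $|a_w|^2\le R$;
- $\pi_{ev}$ is injective on $M_v$, and $\pi_{ew}$ is injective on $M_w$.

On such an edge take $i$ with $|a_v(i)|>\eta$, and let $j=\pi_{ev}(i)$. In any fibre, the entries outside $M_v$ (respectively $M_w$) have total absolute value at most $\eta/4$. So the common fibre sum over $j$ exceeds $3\eta/4$ in absolute value. Hence some $i'\in\pi_{ew}^{-1}(j)$ has $|a_w(i')|>\eta/2$.

Label each vertex $v$ by a random element of $\{i:|a_v(i)|>\eta/2\}$, or arbitrarily if this set is empty. The set has size at most $4R/\eta^2$ when $|a_v|^2\le R$. The expected fraction of satisfied edges is thus at least $\zeta$, a contradiction. ∎

### 3.2 The lattice

Let $\Omega=V\times\{\pm1\}^n$, and write $\|x\|^2=\mathbb E_{\omega\in\Omega}\,x(\omega)^2$. Let $W\subset\mathbb R^\Omega$ be the space of functions
$$w_a(v,\xi)=\langle a_v,\xi\rangle,\qquad a\in H .$$
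Then $\|w_a\|^2=\mathbb E_v|a_v|^2$. The orthogonal projection $P$ onto $W$ is rational and computable in polynomial time. Output the lattice
$$L=(I-\tfrac12P)(2\mathbb Z)^\Omega .$$
For every $y$,
$$\|(I-\tfrac12P)y\|^2=\|y\|^2-\tfrac34\|Py\|^2=\min_{w\in W}\big(\|y-w\|^2+\tfrac13\|w\|^2\big),$$
with the minimum at $w=\frac34Py$.

Let $h(y)=\operatorname{dist}(y,2\mathbb Z+1)^2$. This function has period $2$ and equals $(1-|y|)^2$ on $[-1,1]$. Measuring targets from the centre $(1,\dots,1)$ of the cube, we get
$$\frac{\mu_2(L)^2}{|\Omega|}=\max_{x\in\mathbb R^\Omega}\ \min_{w\in W}\Big(\mathbb E_\omega\, h\big(x(\omega)-w(\omega)\big)+\tfrac13\|w\|^2\Big).\tag{4}$$

### 3.3 The YES case

A satisfying labelling $\lambda$ gives the $\pm1$-valued function $\sigma(v,\xi)=\xi_{\lambda(v)}$, which lies in $W$. Let $\theta$ be a random real number with density $\frac12$ on $[-\frac34,\frac34]$ and atoms of mass $\frac18$ at $\pm\frac34$. Then $\mathbb E\theta^2=9/32$.

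Put $F(y)=\mathbb E\,h(y-\theta)$. This function is continuous and even, and has period $2$. As a distribution on $\mathbb R/2\mathbb Z$, $h''=2-4\delta_0$. Hence $F''=0$ on $(-\frac34,\frac34)$ and $F''=2$ on $(\frac34,\frac54)$. So $F$ is constant on the first interval and convex on the second, and
$$\max F=F(0)=\int_0^{3/4}(1-y)^2\,dy+\frac14\cdot\frac1{16}=\frac{11}{32}.$$

For any $x$, take $w=\theta\sigma$ in (4) and average over $\theta$. Each $w(\omega)$ has the same law as $\theta$, so
$$\mu_2(L)^2/|\Omega|\le\tfrac{11}{32}+\tfrac3{32}=\tfrac7{16}.$$

### 3.4 The NO case

Take $x=0$ in (4), and let $w=w_a\in W$. If $\|w\|^2>3$, the objective exceeds $1$. Otherwise Lemma 5 shows that $\|a_v\|_\infty\le\eta$ for at least a $1-\eta$ fraction of the vertices. Fix such a vertex and put $u=|a_v|^2$.

The Fourier series $h(y)=\frac13+\frac4{\pi^2}\sum_{l\ge1}l^{-2}\cos(\pi ly)$ gives
$$\mathbb E_\xi\, h(\langle a_v,\xi\rangle)=\frac13+\frac4{\pi^2}\sum_{l\ge1}\frac1{l^2}\prod_i\cos\big(\pi l\,a_v(i)\big).$$
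Let $K=\lfloor1/(2\eta)\rfloor$ and $c=\sup_{0<y\le\eta}(-\ln\cos\pi y)/y^2$. Then $c\to\pi^2/2$ as $\eta\to0$.

The product is at least $e^{-cu}$ for $l=1$, and it is nonnegative for $l\le K$. The terms with $l>K$ contribute at least $-1/K$. Therefore
$$\mathbb E_\xi\, h(\langle a_v,\xi\rangle)+\frac u3\ \ge\ \frac13-\frac1K+\frac4{\pi^2}e^{-cu}+\frac u3\ \ge\ \frac13-\frac1K+\frac{1+\ln(12c/\pi^2)}{3c},$$
where the last step minimizes over all real $u$. As $\eta\to0$, the right side tends to
$$\beta=\frac13+\frac{2(1+\ln6)}{3\pi^2}=0.5219\ldots$$

The remaining vertices contribute nonnegative amounts to (4). So for any $\beta'<\beta$, a small enough constant $\eta$ gives $\mu_2(L)^2/|\Omega|>\beta'$. Since $\beta/(7/16)=\gamma_*^2$, Theorem 2 follows for $p=2$. ∎

## 4. All finite $p$

Regev and Rosen [RR] used norm embeddings to transfer lattice hardness from $\ell_2$ to $\ell_p$. For constant distortion, limited independence makes this deterministic.

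**Lemma 6.** Fix $1\le p<\infty$ and $\delta>0$. Let $c_p=(\mathbb E|G|^p)^{1/p}$, where $G$ is a standard Gaussian. In time polynomial in $d$, one can compute a rational $N\times d$ matrix $J$ with
$$(1-\delta)c_p|x|\le N^{-1/p}\|Jx\|_p\le(1+\delta)c_p|x|\qquad(x\in\mathbb R^d).$$

*Proof.* For an integer $k$, take $k$-wise independent uniform signs $\xi_{ij}$, where $i\le d$ and $j\le k^2$. For fixed $k$, there is an explicit uniform sample space for them of size $N=\operatorname{poly}(d)$ [ABI]. Give $J$ one row for each sample point, namely the linear form $X=k^{-1}\sum_{i,j}\xi_{ij}x_i$.

If $|x|=1$, the coefficients of the signs in $X$ have squares summing to $1$, and absolute values at most $1/k$. Consider any sequence of choices $(k,d,x)$ with $|x|=1$ and $k\to\infty$. Each fixed moment of $X$ eventually equals that of the fully independent sum, so it tends to the Gaussian moment. By the method of moments and uniform integrability, $\mathbb E|X|^p\to c_p^p$.

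Since the sequence was arbitrary, a single $k=k(p,\delta)$ works for all $d$ and $x$. ∎

It follows that $\mu_p(JL)$ is within a factor $1\pm\delta$ of $c_pN^{1/p}\mu_2(L)$. Taking $\delta$ small completes the proofs of Theorems 1 and 2, with any fixed $1<\gamma_0<\sqrt{1+\varepsilon g/4}$ for the constants $\varepsilon,g$ of §2.2. ∎

## 5. Proof of Theorem 3

### 5.1 A satisfiability problem with a wide promise

In this section each clause has three literal positions, and repetitions are allowed.

**Lemma 7.** Fix $q=2^d$ with $d\ge1$. Given a collection of *groups*, each a list of $q$ clauses, it is $\Pi_2$-hard to distinguish the following cases.

- YES: however one clause is deleted from each group, all the remaining clauses are simultaneously satisfiable.
- NO: one can select a single clause from each group so that the selected clauses are not simultaneously satisfiable.

*Proof.* We reduce from deciding $\forall X\in\{0,1\}^m\,\exists Y\,\varphi(X,Y)$, where we may assume $m\ge d$. A *table* $f$ assigns a pattern $f(J)\in\{0,1\}^J$ to each $d$-subset $J\subset[m]$. For $i\le m$ put
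$$S_i(f)=\{X\in\{0,1\}^i:\ X|_J\ne f(J)\text{ for all $d$-subsets }J\subset[i]\}.$$
This family shatters no $d$-set, so $|S_i(f)|\le(m+1)^d$ by the Sauer–Shelah lemma. Since $S_{i+1}(f)\subset S_i(f)\times\{0,1\}$, we can list $S_m(f)$ in polynomial time.

Introduce Boolean variables $y_{J,c}$ for $c\in\{0,1\}^J$. The following is an NP predicate of $(\varphi,f,y)$:

> $y_{J,f(J)}=0$ for all $J$, and for every $X\in S_m(f)$ some $Y$ satisfies $\varphi(X,Y)$.

By the Cook–Levin construction we can compute a 3-CNF formula $\psi(f,y,w)$ such that the predicate is equivalent to $\exists w\,\psi(f,y,w)$. For each clause of $\psi$, form a group of $q$ copies of it. For each $J$, form the group of the $q$ unit clauses $y_{J,c}$.

Suppose the quantified formula is true. Given the deletions, let $y_{J,f(J)}$ be the clause deleted from the group of $J$. This defines $f$. Set $y_{J,c}=1$ exactly when $c\ne f(J)$. The predicate holds, so all remaining clauses can be satisfied.

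Suppose instead that no $Y$ works for some $X^*$. Select $y_{J,X^*|_J}$ for each $J$, and one copy of each clause of $\psi$. A satisfying assignment would have $f(J)\ne X^*|_J$ for all $J$. Then $X^*\in S_m(f)$, contradicting the predicate. ∎

### 5.2 A gadget with prescribed holes

Fix a rational $\varepsilon\in(0,1/10)$ and put $\eta=\varepsilon/32$. Choose $q=2^d\ge 2$ with
$$(3/\eta)(1-\eta)^q<1,\tag{5}$$
and put $r=q^2$.

We consider vectors $t=(t_{c,a})\in\mathbb R^{3qr}$. They have one block $t_{c,a}\in\mathbb R^r$ for each clause index $c\in[q]$ and position $a\in[3]$. Define
$$\mathcal T=\{t:\|t_{c,a}\|_1\le2\text{ for all }c,a\},\qquad \mathcal T_c=\{t\in\mathcal T:\|t_{c,a}\|_1\le1-\varepsilon\text{ for }a=1,2,3\}.$$

**Lemma 8.** There are an integer $n$, a full-dimensional rational polytope $E=-E\subset\mathbb R^n$, a rational $n\times3qr$ matrix $V$, and points $h_1,\dots,h_q\in\mathbb R^n$ with the following properties.

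**(G1)** For each $x\in\mathbb R^n$ there is $c_0\in[q]$ such that, for every choice of positions $(a_c)_{c\ne c_0}$, we have $x\in\mathbb Z^n+E+Vt$ for some $t$ with $\|t_{c,a_c}\|_1\le1$ for $c\ne c_0$ and all other blocks zero.

**(G2)** For each $c$, $h_c\notin\mathbb Z^n+(2-7\varepsilon)E+V\mathcal T_c$.

*Proof.* Write $B_\rho$ for the Euclidean ball of radius $\rho$ in $\mathbb R^n$. By Rogers [Ro], there are lattices $\Lambda\subset\mathbb R^n$ with Euclidean covering radius $1$ and covering density
$$\Theta=\operatorname{vol}(B_1)/\det\Lambda=e^{o(n)} .$$
Write $\|x\|_\Lambda=\operatorname{dist}(x,\Lambda)$. In the torus $\mathbb R^n/\Lambda$, a ball of radius $s$ has normalized measure at most $\Theta s^n$. The torus is the image of $B_1$, so it has an $\eta$-net of size at most $(3/\eta)^n$.

**Step 1: random choices.** Put $\rho=2/(\varepsilon\eta)$. Choose the points $h_c$ uniformly in the torus and the columns of $V$ uniformly in $B_\rho$, all independently. Let $e_1,\dots,e_r$ be the standard basis of $\mathbb R^r$. We claim that the following hold with probability tending to $1$ as $n\to\infty$.

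(a) $\|h_c+Vt\|_\Lambda\ge1/2$ for all $c$ and all $t\in\mathcal T$.

(b) There do not exist a point $x$, signs $s_c$ and vectors $u^c\in2\mathcal T$ such that
$$\|x-s_ch_c-Vu^c\|_\Lambda<1-4\eta\quad\text{for all }c\in[q].$$

(c) There do not exist a point $x$, a block $(c,a)$, a $q$-subset $J\subset[r]$, signs $s_j$ and vectors $u^j\in2\mathcal T$ such that
$$\|u^j_{c,a}-e_j\|_1\le1-\varepsilon\quad\text{and}\quad\|x-s_jh_c-Vu^j\|_\Lambda<1-4\eta\quad\text{for all }j\in J .$$

To prove the claim, round $x$ to the net of the torus. Round each of $t,u^c,u^j$ to an $(\eta/\rho)$-net, in $\ell_1$, of the compact set in which it is required to lie. Since $|Vu|\le\rho\|u\|_1$, each rounding changes a distance by at most $\eta$. Apart from $x$, the number of discrete choices is bounded independently of $n$.

Thus (a) fails with probability $O(\Theta(\frac12+\eta)^n)=o(1)$.

For (b), fix the rounded data and condition on $V$. The points $h_c$ are independent, so all $q$ distances are below $1-2\eta$ with probability at most
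$$\alpha:=\Theta^q(1-2\eta)^{nq}.$$

For (c), fix the rounded data. Condition on everything except the columns $v_i$, $i\in J$, of block $(c,a)$. Let $M=(u^j_{c,a}(i))_{j,i\in J}$. Every row of $M-I$ has $\ell_1$ norm at most $1-\varepsilon$. So $M$ is invertible, and every row of $M^{-1}$ has $\ell_1$ norm at most $1/\varepsilon$. The tuple $(Vu^j)_{j\in J}$ is therefore uniform on a translate of the convex body
$$D=(M\otimes I_n)(B_\rho^{\,q})\supset B_{\varepsilon\rho}^{\,q}=B_{2/\eta}^{\,q}.$$
Any translate of the Voronoi cell of $\Lambda^q$ that meets $D$ lies in $D+B_2^{\,q}\subset(1+\eta)D$. Hence a $\Lambda^q$-periodic set of density at most $\alpha$ occupies at most a fraction
$$\alpha(1+\eta)^{nq}\le\Theta^q(1-\eta)^{nq}$$
of $D$. This bounds the probability that all $q$ distances are below $1-2\eta$.

By the union bound and (5), the probability that (b) or (c) fails is $O\big(\Theta^q(3/\eta)^n(1-\eta)^{nq}\big)=o(1)$. This proves the claim. Fix $n$, $V$ and the $h_c$ satisfying (a)–(c).

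**Step 2: the body.** Put $Z_c=\{\pm h_c\}+V\mathcal T_c+\Lambda$ and $Z=\bigcup_cZ_c$. Define
$$E=\{e\in B_1:\ 2\langle e,z\rangle\le(1+\varepsilon)|z|^2\text{ for all }z\in Z\}.$$
We have $Z=-Z$, and $|z|\ge1/2$ on $Z$ by (a). So $E$ is a symmetric convex body containing $B_{1/4}$. Testing a point $z\in Z$ against its own inequality gives
$$Z\cap sE=\emptyset\qquad\text{for }0<s<2/(1+\varepsilon).\tag{6}$$

On the other hand,
$$\operatorname{dist}(y,Z)\ge1-4\eta\quad\Longrightarrow\quad y\in\Lambda+E.\tag{7}$$
Indeed, let $e$ be a shortest vector of $y+\Lambda$, so $|e|\le1$. For $z\in Z$ we have $|e-z|^2\ge1-8\eta=1-\varepsilon/4$. Hence
$$2\langle e,z\rangle=|e|^2+|z|^2-|e-z|^2\le|z|^2+\varepsilon/4\le(1+\varepsilon)|z|^2 .$$

**Step 3: covering.** Given $x$, use (b) to choose $c_0$ such that $x$ is at distance at least $1-4\eta$ from $\{\pm h_{c_0}\}+V(2\mathcal T)+\Lambda$. Let positions $(a_c)_{c\ne c_0}$ be given. For $j\in[r]$, let $\tau^j$ equal $e_j$ in each block $(c,a_c)$ with $c\ne c_0$, and zero elsewhere.

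Say that $c$ *spoils* $j$ if $\operatorname{dist}(x-V\tau^j,Z_c)<1-4\eta$. In that case there are a sign $s_j$ and a vector $u^j\in\tau^j+\mathcal T_c\subset2\mathcal T$ with
$$\|x-s_jh_c-Vu^j\|_\Lambda<1-4\eta .$$
By its choice, $c_0$ spoils no index. If $c\ne c_0$, then $\|u^j_{c,a_c}-e_j\|_1\le1-\varepsilon$, so by (c) it spoils fewer than $q$ indices.

Since $r=q^2$, some $j$ is unspoiled. By (7), $x\in\Lambda+E+V\tau^j$. This is (G1), with $\Lambda$ in place of $\mathbb Z^n$.

**Step 4: rationality.** Change coordinates so that $\Lambda=\mathbb Z^n$. Choose a rational matrix $V'$ with $(V-V')\mathcal T\subset\varepsilon E$. Choose a symmetric rational polytope $E'$ with $(1+\varepsilon)E\subset E'\subset(1+2\varepsilon)E$. Then (G1) holds for $E',V'$.

If (G2) failed for $E',V'$, then $Z$ would meet $sE$ for
$$s=(2-7\varepsilon)(1+2\varepsilon)+\varepsilon<2-2\varepsilon<2/(1+\varepsilon).$$
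This contradicts (6). ∎

The gadget depends only on $\varepsilon$, so it is a fixed finite part of the reduction.

### 5.3 The reduction

Take an instance of Lemma 7. For each group $g$, introduce variables $y_g\in\mathbb R^n$ and $t_g\in\mathbb R^{3qr}$. Each literal occurrence $o=(g,c,a)$ then has its own block $t_o\in\mathbb R^r$. Let $\widetilde K$ be the set of all $u=(y_g,t_g)_g$ satisfying:

- $y_g\in E$ for every group $g$;
- $\|t_o\|_1\le1$ for every occurrence $o$;
- $\|t_o\|_1+\|t_{o'}\|_1\le1$ whenever $o$ and $o'$ carry complementary literals.

This is a bounded, full-dimensional, symmetric polytope. Since $E$ and $r$ are fixed, it has polynomially many defining inequalities. So we can compute a rational matrix $F$ of full column rank with $\widetilde K=\{u:\|Fu\|_\infty\le1\}$.

Define the surjective linear map $\Phi(u)=(y_g+Vt_g)_g\in\mathbb R^N$. Put $K=\Phi(\widetilde K)$ and
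$$\mu=\min\{s\ge0:\mathbb Z^N+sK=\mathbb R^N\}.$$

*In the YES case, $\mu\le1$.* Given a target $(x_g)_g$, delete from each group $g$ the clause $c_0$ that (G1) assigns to $x_g$. Take an assignment satisfying all remaining clauses, and choose the position of one true literal in each of them. By (G1), $x_g\in\mathbb Z^n+y_g+Vt_g$ with $y_g\in E$. Only the chosen occurrences have nonzero blocks, and each such block has $\ell_1$ norm at most $1$. No two chosen literals are complementary, so $(y_g,t_g)_g\in\widetilde K$.

*In the NO case, $\mu>2-7\varepsilon$.* Let $c(g)$ be an unsatisfiable selection, and consider the target $(h_{c(g)})_g$. Suppose it lies in $\mathbb Z^N+\Phi(u)$ for some $u\in(2-7\varepsilon)\widetilde K$. Then each $t_g$ lies in $\mathcal T$, and (G2) shows that $t_g\notin\mathcal T_{c(g)}$. So every selected clause has an occurrence $o$ with $\|t_o\|_1>1-\varepsilon$.

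No two such occurrences are complementary, because $2-2\varepsilon>2-7\varepsilon$. Setting their literals true satisfies the selection, a contradiction.

It remains to express $\mu$ as an $\ell_\infty$ covering radius. Compute a rational basis $k_1,\dots,k_l$ of $\ker\Phi$, scaled so that $\sum_i\|Fk_i\|_\infty\le\varepsilon$. Let $\Gamma$ be the lattice generated by the $k_i$ and by the vectors with $y\in\mathbb Z^N$ and $t=0$. It has full rank in $u$-space, and $\Phi(\Gamma)=\mathbb Z^N$. We claim that
$$\mu\le\mu_\infty(F\Gamma)\le\mu+\varepsilon .$$

If $\Gamma+s\widetilde K$ is the whole space, then applying $\Phi$ gives $\mu\le s$. Conversely, every $u$ lies in $\Gamma+\mu\widetilde K+\ker\Phi$. Rounding coefficients in the basis $k_i$ shows that $\ker\Phi\subset\Gamma+\varepsilon\widetilde K$. This proves the claim.

Output the lattice $F\Gamma$. Its covering radius is at most $1+\varepsilon$ in the YES case, and exceeds $2-7\varepsilon$ in the NO case. Since $\varepsilon$ can be any small rational constant, Theorem 3 follows. ∎
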